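\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\def\Qm{\mathbb Q}\def\Zm{\mathbb Z}\def\Fm{\mathbb F}\def\Tm{\mathbb T}
\def\Am{\mathbb A}\def\Bm{\mathbb B}\def\Em{\mathbb E}
\def\OC{\mathcal O}\def\VC{\mathcal V}\def\GC{\mathcal G}\def\LC{\mathcal L}
\def\KC{\mathcal K}\def\BC{\mathcal B}\def\EC{\mathcal E}\def\UC{\mathcal U}
\def\WC{\mathcal W}\def\AC{\mathcal A}\def\RC{\mathcal R}
\def\mf{\mathfrak m}\def\Flb{\overline{\Fm}_l}\def\Qlb{\overline{\Qm}_l}
\DeclareMathOperator{\sh}{Sh}\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Lie}{Lie}
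\DeclareMathOperator{\spec}{Spec}
\def\reg{\mathrm{reg}}\def\Iw{\mathrm{Iw}}
\def\rem{\smallskip\noindent\textit{Remark.~}}

\begin{document}
\title[Automorphic congruences for torsion classes]{Automorphic congruences for all torsion classes of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Shimura variety of Hodge type of dimension $d$, we prove that the interior cohomology modulo $l^m$, in every degree, is a subquotient, as a Hecke and Galois module, of a lattice in copies of the middle degree cohomology in characteristic zero. The weight is unchanged, and so is the level outside $2d+1$ auxiliary primes. There is no hypothesis on $l$ or on the residual eigensystem, and no nilpotent ideal. We then determine the possible Galois constituents of the modulo $l$ cohomology of Kottwitz--Harris--Taylor varieties, and we prove that the non-Eisenstein cohomology of compact ball quotients attached to hermitian forms is free and concentrated in the middle degree.
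\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Since the work of Deligne and Serre, many automorphic congruences have been obtained by lifting a modulo $l$ eigenclass to characteristic zero. In the cohomology of a Shimura variety $\sh_K$ this works for classes coming from the free quotient of the integral cohomology. For the other classes there are two difficulties.
\begin{itemize}
\item[(a)] A torsion eigenclass need not lift at its own level. Scholze's theorem \cite{Sc} lifts it, but changes the weight and the level at $l$, so that one loses control of the Galois representation at $l$.
\item[(b)] Even when the Hecke eigenvalues lift, this says little about the Galois module carried by the class. Emerton and Gee \cite[Introduction]{EG} ask whether, for signature $(1,n-1)$, its constituents are those of the representation attached to the eigenvalues. They also ask whether that representation is reducible when the degree is not the middle one.
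\end{itemize}

\noindent - The usual way around (a) is to localize at a generic maximal ideal, where for compact varieties there is no torsion \cite{CS,Ko2,DHKZ,YZ}. This removes the classes we want to understand. For $U(n,n)$ and arbitrary ideals, A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} give a spherical Hecke operator killing the cohomology below the middle degree, and obtain results on torsion classes up to an error killed by such an operator. For Kottwitz--Harris--Taylor (KHT) varieties, Boyer \cite{Bo1} uses the Newton stratification to lift the residual eigensystem of a torsion class in the same weight, raising the level at one place. In \cite{Bo3}, our starting point, he compares the torsion attached to two congruent Harris--Taylor local systems at a banal place, and deduces congruences between non-tempered representations.

\noindent - For (b), the first question is treated in \cite{EG} under hypotheses on the image of Galois. For KHT varieties, the second is known when $n\leq 3$ or when the image contains suitable elements \cite{Ko1}, and when $[F(\zeta_l):F]$ is large \cite{Bo2}.

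\medskip
In this article we work at the other extreme from the banal case, with primes $p\equiv1$ modulo a large power of $l$. Let $(G,X)$ be of Hodge type and of dimension $d$, and let $\VC$ be a lattice, over the integers $\OC$ of an $l$-adic field with uniformizer $\varpi$, in a representation $\xi$ of $G$. Write $H^*_!$ for the image of $H^*_c$ in $H^*$; it is the whole cohomology when $\sh_K$ is compact.

\begin{ithm}[cf.\ theorem \ref{thm-main}]
For every prime $l$ and every $m\geq1$ there is an integer $N$, independent of $K$ and $\VC$, with the following property. Let $Q$ be any set of $2d+1$ primes $p\equiv1 \bmod l^N$ at which $G$ is split and $K$ is hyperspecial. Let $K(Q)\subset K$ be the principal congruence subgroup, and let $H^{\reg}$ be the part of $H^d_!(\sh_{K(Q)},\VC[1/l])$ which is a regular tame principal series at every $p\in Q$. Then every combination of Galois elements and Hecke operators prime to $lQ$ which kills $H^{\reg}$ also kills $H^*_!(\sh_K,\VC/\varpi^m)$. If $\sh_K$ is compact, it is even zero on $R\Gamma(\sh_K,\VC/\varpi^m)$.
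\end{ithm}

So every such eigenclass, torsion or non-tempered, is congruent to automorphic forms of the middle degree with the same weight and the same level at $l$. For unitary groups these forms are tempered; congruences between tempered and non-tempered forms of the same weight were asked for in \cite{Bo1}. We also get Galois determinants with no nilpotent ideal (corollary \ref{coro-det}). As theorem A is Galois equivariant, it applies to (b).

\begin{ithm}[cf.\ theorem \ref{thm-const}]
For a KHT variety, every irreducible Galois subquotient of $H^*(\sh_K,\VC\otimes\Flb)_\mf$ is a constituent of the $n$-dimensional representation attached to $\mf$, for all $l$ and all $\mf$.
\end{ithm}

\begin{ithm}[cf.\ theorem \ref{thm-ball}]
Let $F\neq E_0$ be a CM field containing an imaginary quadratic field $E_0$. Let $X_K$ be the Shimura variety of a hermitian space over $F$ of signature $(n-1,1)$ at one place and positive definite at the others. For every $l$, the irreducible Galois subquotients of $H^i(X_K,\Flb)$ have dimension at most $i+1$. If $\bar\rho_\mf$ is irreducible, then $H^*(X_K,\VC)_\mf$ is free and concentrated in degree $n-1$.
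\end{ithm}

Theorem C uses special divisors. We do not prove it for division algebras or for other signatures. In the non-compact case, theorem A says nothing about classes coming from the boundary.

\medskip
The proof of theorem A has two parts. In \S\ref{para-torsion} we show that an explicit central element of $\Zm[1/p][G(\Fm_p)]$, given by the same formula for all $p$, kills the cohomology below the middle degree. The computation behind this (\S\ref{para-mono}) is an integral form of the description of the geometric Sen operator by Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. It is applied to characters of the kind introduced by Rodier \cite{Ro}. In \S\ref{para-congruence} we use that the $2d+1$ elements so obtained behave like a regular sequence which is longer than the amplitude of the cohomology complex. This is inspired by the use of Taylor--Wiles primes and of depth in \cite{CG}, but needs neither patching nor deformation rings.

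\section{Notations about representations of $G(\Qm_p)$}
\label{para-rep}

Fix a based root datum with Weyl group $W$, and a strictly dominant cocharacter $\nu_0$. Fix also a finite set $\Sigma$ of non-zero cocharacters, stable under $W$ and under $\nu\mapsto-\nu$, and containing $\nu_0-w\nu_0$ for all $w\neq1$. Any finite set of non-zero cocharacters is contained in such a $\Sigma$.

In this section $G$ is the split group over $\Zm_p$ with this root datum, $B=TU$ is its Borel subgroup and $U^-$ is opposite to $U$. Let $K(p)$ and $\Iw^+$ be the preimages of $1$ and $U(\Fm_p)$ in $G(\Zm_p)$, and let $T^+=T(\Zm_p)\cap K(p)$.

\begin{nota}
Choose a generator $g_p$ of $\Fm_p^\times$, and let $e_U$ be the idempotent of $U(\Fm_p)$. In $\Zm[1/p][G(\Fm_p)]$ we set
$$t_0=\nu_0(g_p),\qquad \delta_p=\prod_{\nu\in\Sigma}\bigl(1-\nu(g_p)\bigr),\qquad z_p=\sum_{g\in G(\Fm_p)/B(\Fm_p)} g\,(\delta_p\,t_0\,e_U)\,g^{-1}.$$
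\end{nota}

As $\delta_pt_0e_U$ commutes with $B(\Fm_p)$, the element $z_p$ is well defined and central. It kills every module killed by $\delta_pe_U$. The element $\delta_pe_U$ is fixed by the anti-involution $g\mapsto g^{-1}$.

\begin{defin}
A character $\chi$ of $T(\Fm_p)$ in characteristic zero is \emph{regular} if $\chi(\delta_p)\neq0$, that is, if $\chi\circ\nu\neq1$ for all $\nu\in\Sigma$. An irreducible representation of $G(\Qm_p)$ is \emph{regular} if it is a subquotient of a principal series induced from a tame character whose restriction to $T(\Zm_p)$ is regular.
\end{defin}

\begin{lemma}\label{lem-z}
In characteristic zero, $z_p$ kills every irreducible representation of $G(\Fm_p)$ which is not of the form $\Ind_{B(\Fm_p)}^{G(\Fm_p)}\chi$ with $\chi$ regular. For every character $\Theta$ of $T(\Fm_p)$ with values in a $\Zm[1/p]$-algebra, $z_p$ acts on $\Ind_{B(\Fm_p)}^{G(\Fm_p)}\Theta$ by the scalar $\Theta(\delta_p)\sum_{w\in W}\Theta(w(t_0))$.
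\end{lemma}

\begin{proof}
A regular $\chi$ has trivial stabilizer in $W$, so $\Ind\chi$ is irreducible. If $\delta_pe_U$ does not kill an irreducible representation, then its $U(\Fm_p)$-invariants contain a regular character. This gives the first assertion.

For the second we may take $\Theta$ universal, and then reduce to a character $\chi$ in characteristic zero. The $U(\Fm_p)$-invariants of $\Ind\chi$ are $\bigoplus_w w\chi$, and $\delta_p$ is $W$-invariant. If $\chi(\delta_p)=0$, both sides vanish. Otherwise $z_p$ is a scalar by Schur's lemma, and we compute it by taking the trace.
\end{proof}

\begin{lemma}\label{lem-local}
Let $H$ be a smooth representation of $G(\Qm_p)$ over a $\Zm[1/p,\mu_{p^\infty}]$-algebra. Let $J$ be an open pro-$p$ subgroup and $\chi:J\to\mu_{p^\infty}$ a smooth character which is trivial on $J\cap B(\Qm_p)$. If the projector $e_\chi$ kills $H$, then $\delta_p$ kills $H^{\Iw^+}$.
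\end{lemma}

\begin{proof}
Let $q:H\to M$ be the projection to the coinvariants under $T^+U(\Qm_p)$. It is injective on $H^{\Iw^+}$. Indeed, if $q(v)=0$, then $v$ is killed by averaging over $t^{-1}U(\Zm_p)t$ for $t\in T(\Qm_p)$ dominant enough. By the Iwahori decomposition it is then killed by the Hecke operator $[\Iw^+t\,\Iw^+]$, which is invertible since $p$ is \cite{Vi}.

Consider the smooth functions $f:G(\Qm_p)\to M$ with $f(bg)=bf(g)$ for $b\in B(\Qm_p)$, all of whose right translates are killed by $e_\chi$. This space is stable under right translations $R(g)$, and under the action of $T(\Fm_p)$ on the values. It contains $f_v:g\mapsto q(gv)$ for every $v\in H$. For $v\in H^{\Iw^+}$, lift $t_0$ to $T(\Zm_p)$ and put
$$f=\prod_{w\neq1}\bigl(R(t_0)-w(t_0)\bigr)f_v .$$
Then $f$ is $\Iw^+$-invariant and vanishes at the representatives of all $w\neq1$. So it is supported on $B(\Qm_p)\Iw^+$. Moreover $f(1)=q(\delta'v)$, where $\delta'=\prod_{w\neq1}(t_0-w(t_0))$ divides $\delta_p$.

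For a suitable $t\in T(\Qm_p)$, the function $f'=R(t)f$ is supported on $B(\Qm_p)U'$ and is right $U'$-invariant, with $U'\subset U^-(\Qm_p)\cap\ker\chi$ compact open. The pro-$p$ group $J\cap B(\Qm_p)$ acts trivially on $M$. Hence, on $J\cap B(\Qm_p)U'=(J\cap B(\Qm_p))U'$, we have $\chi=1$ and $f'=tf(1)$. The relative volume of this set in $J$ is a power of $p$. So $(e_\chi f')(1)=0$ gives $f(1)=0$, and then $\delta'v=0$.
\end{proof}

The injectivity of $q$ also shows that an irreducible $\pi_p$ in characteristic zero is regular as soon as $\pi_p^{K(p)}$ contains $\Ind\chi$ with $\chi$ regular.

\section{Shimura varieties and their local systems}
\label{para-shimura}

From now on $(G,X)$ is a Shimura datum of Hodge type, with reflex field $E$ and of dimension $d$. We use \S\ref{para-rep} for the root datum of $G_{\overline\Qm}$. For a neat level $K=\prod_pK_p$ we denote by $\sh_K$ the Shimura variety over $E$. Cohomology is always taken over $\overline E$.

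Fix a prime $l$, a finite extension $L/\Qm_l$ with integers $\OC$ and uniformizer $\varpi$, and an isomorphism $\Qlb\simeq\mathbb C$. Let $\VC$ be a finite free $\OC$-module with a continuous action of $K_l$; the same letter denotes the associated local system. If $\VC$ is a lattice in an algebraic representation $\xi$, then $H^*_!(\sh_K,\VC)\otimes\Qlb$ is a sum of Hecke modules $(\pi^\infty)^K$, with $\pi$ discrete automorphic and $\xi$-cohomological.

Let $S$ be a finite set of primes containing $l$, outside which $K$ is hyperspecial. We write $\Tm^S$ for the unramified Hecke algebra over $\OC$.

\begin{nota}
Let $Q$ be a finite set of primes $p\neq l$ at which $G$ is split and $K_p$ is hyperspecial.
\begin{itemize}
\item $K(Q)$ is obtained from $K$ by replacing $K_p$ by $K(p)$ for $p\in Q$. The covering $\sh_{K(Q)}\to\sh_K$ is Galois with group $\Gamma=\prod_{p\in Q}G(\Fm_p)$.
\item $\RC$ is the tensor product of $\OC[\gal(\overline E/E)]$ with the Hecke algebra of level $K$ at all the primes outside $Q\cup\{l\}$.
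\item $H^{\reg}$ is the part of $H^d_!(\sh_{K(Q)},\VC[1/l])$ on which $\Gamma$ acts through representations $\bigotimes_p\Ind\chi_p$, with all the $\chi_p$ regular.
\end{itemize}
\end{nota}

The complexes $R\Gamma_c(\sh_{K(Q)},\VC)$ and $R\Gamma(\sh_{K(Q)},\VC)$ are represented by complexes of finite free $\OC[\Gamma]$-modules in degrees $[0,2d]$, as one sees by triangulating the Borel--Serre compactification. The ring $\RC$ acts on them in the derived category of $\OC[\Gamma]$-modules, compatibly with the natural map $\iota:R\Gamma_c\to R\Gamma$. Taking $\Gamma$-invariants, or equivalently coinvariants, gives the complexes of level $K$.

\section{Monodromy of a $p$-divisible group on a small ball}
\label{para-mono}

Let $p\neq l$ be odd and let $C/\Qm_p$ be complete and algebraically closed. Fix a generator $(\zeta_k)_k$ of $\Zm_p(1)$. Let $\Bm_h$ be the closed polydisc $|y_1|,\dots,|y_d|\leq|p|^h$ over $C$. Its ring of integral functions is $R_h=\OC_C\langle u\rangle$, where $u=y/p^h$.

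Let $\GC$ be a $p$-divisible group over $R_0$ with fibre $\GC_0$ at the origin. We assume that modulo $p$ it is identified with the constant family $\GC_0$. Put $\mathsf T=T_p\GC_0$ and $\omega_0=\omega_{\GC_0^\vee}$. We use the following facts.
\begin{itemize}
\item The universal vector extensions of $\GC$ and of $\GC_0\times R_0$ are canonically the same group $\Em$ \cite{Me}. Split $\Lie\Em=(\omega_0\oplus\Lie\GC_0)\otimes R_0$. The vector part $\omega$ of $\Em\to\GC$ is then the graph of some $\varphi\in\Hom(\omega_0,\Lie\GC_0)\otimes pR_0$ with $\varphi(0)=0$. The linear term $\kappa$ of $\varphi$ is the Kodaira--Spencer map.
\item If $v$ is a $p^k$-torsion section of $\GC$ and $\tilde v$ lifts it to $\Em$, then $p^k\tilde v$ lies in $\omega$, and its class $\alpha_k(v)$ modulo $p^k$ depends only on $v$. We have $\alpha_k(v)\equiv\alpha_s(p^{k-s}v)\bmod p^s$. At the origin, the limit $\alpha:\mathsf T\otimes\OC_C\to\omega_0$ is the Hodge--Tate map, up to sign \cite[\S3.2]{SW}.
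\item An element $f\in\mathsf T^\vee=\Hom(\GC_0,\mu_{p^\infty})$ has a differential $df$. Define $\beta:\Lie\GC_0\to\mathsf T\otimes\OC_C$ by $f\circ\beta=df$. The sequence given by $\beta$ and $\alpha$ is exact after inverting $p$. The cokernels of $\alpha$ and of the transpose of $\beta$ are killed by $p$ \cite[Th.~II.1.1]{Fa}.
\end{itemize}
We set $\theta(y)=\beta\circ\kappa(y)\circ\alpha\in\End(\mathsf T)\otimes\OC_C$. Let $\rho$ be the monodromy representation of $T_p\GC$ on $\mathsf T$.

\begin{prop}\label{prop-mono}
\begin{enumerate}[(i)]
\item On $\Bm_h$, $h\geq1$, we have $\rho\equiv1\bmod p^{h-1}$.
\item Let $s\geq1$, $h\geq2s+1$, $k=h+s-1$, and let $Y:\End(\mathsf T)\to\Zm_p$ be linear. The character $\chi_Y(\sigma)=\zeta_k^{Y(\rho(\sigma)-1)}$ of $\pi_1(\Bm_h)$ is the Kummer character of a $p^k$-th root of $\exp\bigl(p^hY(\theta(u))\bigr)$.
\item If moreover $\|Y\circ\theta\|\geq|p|^{s-1}$, the rank one $\Flb$-local system $\chi_Y$ has no cohomology on $\Bm_h$. In particular it is non-trivial.
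\end{enumerate}
\end{prop}

\begin{proof}
For any $k$, take a connected Galois covering of $\Bm_h$ trivializing $\GC[p^k]$, with ring of integral functions $R'$ and a point $o$ above the origin. Let $v\in\GC[p^k](R')$, choose a lift $\tilde v\in\Em(R')$, and let $f\in\mathsf T^\vee$, viewed as a character of $\Em$. Put $w=f(\tilde v)\in R'^\times$. The restriction of $f$ to the vector group $\omega$ is the exponential of its differential. Hence
\begin{equation}\label{eq-w}
w^{p^k}=\exp\bigl(df(\varphi(w_0))\bigr),
\end{equation}
where $w_0\in\omega_0\otimes R'$ is the component of $p^k\tilde v$. For $\sigma$ in the Galois group, the value of $\sigma w/w$ at $o$ is $f\bigl((\rho(\sigma)-1)v(o)\bigr)$. We will use that distinct roots of unity of $p$-power order are not congruent modulo $p$.

(i) Take $k=h-1$. As $\varphi\equiv0\bmod p^h$ on $\Bm_h$, equation \eqref{eq-w} shows that $w$ is congruent modulo $p$ to a root of unity, which is constant. So $\sigma w/w\equiv1\bmod p$, and $f\bigl((\rho(\sigma)-1)v(o)\bigr)=1$ for all $f$ and $v$.

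(ii) By (i), $\GC[p^s]$ has trivial monodromy on $\Bm_{s+1}$, so its sections and their images under $\alpha_s$ are defined over $R_{s+1}$. As $h\geq2s+1$, the elements of $R_{s+1}$ are constant modulo $p^s$ in $R_h$. Thus $w_0\equiv\alpha(v(o))\bmod p^s$. We also have $\varphi\equiv p^h\kappa(u)\bmod p^{2h}$. Therefore
$$df(\varphi(w_0))\equiv p^hf\bigl(\theta(u)v(o)\bigr)\bmod p^{h+s},$$
where $v(o)$ is lifted to $\mathsf T$. Since $h+s-k=1$, there is $w'\equiv w\bmod p$ with $w'^{\,p^k}=\exp\bigl(p^hf(\theta(u)v(o))\bigr)$. The root of unity $\sigma w'/w'$ is congruent to $\sigma w/w$, so it equals $f\bigl((\rho(\sigma)-1)v(o)\bigr)$. This is (ii) for $Y=v(o)\otimes f$, and the general case follows by additivity.

(iii) After a linear change of coordinates, $p^hY(\theta(u))=au_1$ with $|p|^k\leq|a|\leq|p|$. The Kummer covering is then the product of a polydisc with $\{w:|w^{p^k}-1|\leq|a|\}$. This set is the preimage of a closed disc by a polynomial, so it is a disjoint union of closed discs. One of them contains $\{|w-1|\leq|p|^{1/(p-1)}\}$, hence $\mu_p$. So the cohomology of the covering is concentrated in degree $0$, and $\mu_p$ acts trivially on it. It therefore contains no faithful character of $\mu_{p^k}$.
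\end{proof}

\section{Torsion outside the middle degree}
\label{para-torsion}

\begin{thm}\label{thm-kill}
Let $p\neq l$ be an odd prime at which $G$ is split and $K_p$ is hyperspecial. For every $m\geq1$, the element $\delta_pe_U$, and hence $z_p$, kills
$$H^i(\sh_{K^pK(p)},\VC/\varpi^m)\ \text{ for } i<d,\qquad H^i_c(\sh_{K^pK(p)},\VC/\varpi^m)\ \text{ for } i>d.$$
\end{thm}

\begin{proof}
The second assertion is the Poincar\'e dual of the first one. For the first, by lemma \ref{lem-local} it suffices to find $(J,\chi)$ as in that lemma such that $e_\chi$ kills $\varinjlim_{K'_p}H^i(\sh_{K^pK'_p},\VC/\varpi^m)$ for $i<d$, after an unramified extension of scalars. By d\'evissage and the Hochschild--Serre spectral sequence, we may shrink $K^p$ and take the coefficients to be $\Flb$. So we look for $(J,\chi)$, with $J\subset K_p$, such that the local system $\LC$ on $\sh_K$ attached to $\Ind_J^{K_p}\chi$ has no cohomology in degrees $i<d$. We work over $\mathbb C_p$.

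\smallskip
(a) \textit{The Siegel embedding.} By Zarhin's trick, embed $G$ in the similitude group of a symplectic space having a self-dual $K$-stable lattice $\mathsf S$. With $K^p$ small, we get a finite unramified map from $\sh_K$ to a Siegel variety $\AC$ of level prime to $p$. It extends to a finite map $\sh_K^*\to\AC^*$ of minimal compactifications. It also extends to a map $\overline\sh_K\to\overline\AC$ of smooth projective toroidal compactifications with strict normal crossings boundary. The logarithmic differential of the latter is injective on every fibre, because it is the canonical extension of an injection of automorphic vector bundles \cite{Ha}. We use the models of $\AC^*$ and $\overline\AC$ over $\Zm_p$ constructed in \cite{FC}.

Lift a power of the Hasse invariant to a section $\mathrm{Ha}$ of an ample power of the Hodge bundle on $\AC^*$. Let $Z\subset\sh_K^*$ be its zero locus, and let $\WC\supset Z$ be the quasi-compact open set $|\mathrm{Ha}|\leq|p|$ of the associated adic space. Write $\WC^\circ$ for its intersection with $\sh_K$, and $j:\sh_K\to\sh^*_K$.

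The complex $Rj_*\LC[d]$ lies in perverse degrees $\geq0$, and $\sh_K^*-Z$ is affine. By Artin's theorem, $H^i(\sh_K,\LC)\to H^i(Z,Rj_*\LC)$ is injective for $i<d$. By the comparison theorems of \cite[\S\S3.7--3.8]{Hu}, this map factors through $H^i(\WC^\circ,\LC)$. It thus suffices to arrange that $R\Gamma(\WC^\circ,\LC)=0$.

\smallskip
(b) \textit{Small balls.} Cover the preimage of $\WC$ in $\overline\sh_K$ by finitely many affinoids $\UC$. We choose them with \'etale coordinates $t_1,\dots,t_d$ in which the boundary is $t_1\cdots t_e=0$, and mapping into the tube of an affine open of the special fibre of $\overline\AC$. Their intersections are of the same kind, and we add them to the list. By Mayer--Vietoris, it suffices to get $R\Gamma(\UC^\circ,\LC)=0$ for each of them, where $\UC^\circ$ is the complement of the boundary.

Let $D_1,\dots,D_d$ be the commuting derivations $t_i\partial_i$ for $i\leq e$ and $\partial_i$ for $i>e$, multiplied by a large power of $p$. Then $\exp(\sum y_iD_i)$ defines a morphism $a:\Bm_0\times\UC^\circ\to\UC^\circ$. It is the identity at $y=0$, and is congruent to the projection modulo $p$. For a rank one geometric point $x\in\UC^\circ(C)$, let $a_x:\Bm_0\to\UC^\circ$ be its orbit. We claim that the pull-back by $a_x$ of the Tate module of the universal abelian variety is $T_p\GC$ for some $\GC$ as in \S\ref{para-mono}, with the same Hodge--Tate filtration at the origin, and that
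\begin{equation}\label{eq-ks}
\|\kappa(y)\|\geq|p|^c\|y\|\qquad\text{with $c$ independent of $x$.}
\end{equation}

If $x$ has good reduction, $\GC$ is the $p$-divisible group of the abelian scheme, and $\kappa$ is the differential of $a_x$ in $\AC$. The logarithmic differential of $\UC\to\overline\AC$ has a left inverse on the affinoid $\UC$, which is bounded. This gives \eqref{eq-ks}.

In general $a_x$ factors through a boundary chart of \cite[Ch.~IV]{FC}. This chart is a completed torus embedding of a torsor $\Xi$ under a split torus. The scheme $\Xi$ carries the universal polarized $1$-motive, whose Tate module is that of the Mumford quotient \cite[III.7]{FC}. As $R_0[1/p]^\times=C^\times R_0^\times$, translating $a_x$ by a $C$-point of the torus gives a morphism $\spec R_0\to\Xi$. Let $\GC$ be the $p$-divisible group of the resulting $1$-motive. It is constant modulo $p$ once the $D_i$ are multiplied by one more factor $p$.

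The translation multiplies the period map by a constant. A choice of compatible $p$-power roots of this constant identifies the Tate modules, and is the identity on the Tate module of the semi-abelian part. That part determines the Hodge--Tate filtration \cite[Prop.~3.3.1]{Sc}. Finally, the Kodaira--Spencer map of the universal $1$-motive is a split injection on the tangent bundle of $\Xi$ (\cite[III.9]{FC}, \cite{BM}), and invariant vector fields identify this bundle with the logarithmic tangent bundle of the chart. So \eqref{eq-ks} holds as before, and the claim is proved.

\smallskip
(c) \textit{The image of $\theta$.} Lift $x$ to a point $\tilde x$ of infinite level at $p$. This identifies $\mathsf T$ with $\mathsf S\otimes\Zm_p$, and $\rho$ takes values in $K_p$. The Hodge--Tate filtration is then a point $z$ of the flag variety $\mathrm{Fl}$ of $G$ \cite[Th.~2.1.3]{CS}. Let $\mathfrak p_z\subset\mathfrak g_C$ be the corresponding parabolic subalgebra. Its nilradical $\mathfrak n_z$ has dimension $d$, and consists of the elements of $\mathfrak g_C$ whose kernel contains, and whose image is contained in, $\beta(\Lie\GC_0)\otimes C$.

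If $g\in G(\Qm_p)$ satisfies $g\equiv1\bmod p^{h-1}$, then $g-1\equiv\log g\bmod p^{2h-2}$. So if $Y$ vanishes on $\mathfrak g$, the character $\chi_Y$ of proposition \ref{prop-mono} is trivial for every $s$. By part (iii), $Y\circ\theta=0$. Hence $\theta$ takes values in $\mathfrak n_z$. By \eqref{eq-ks} we have $\|\theta(y)\|\geq|p|^{c+2}\|y\|$, so $\theta$ is an isomorphism from $C^d$ onto $\mathfrak n_z$.

\smallskip
(d) \textit{Choice of $(J,\chi)$.} Choose $Y:\End(\mathsf S\otimes\Zm_p)\to\Zm_p$ whose restriction to $\mathfrak g$ is the Killing pairing with a regular nilpotent element $e$ of $\Lie U$. Then $Y$ vanishes on $\Lie B$. It vanishes on $\mathfrak n_z$ if and only if $e\in\mathfrak p_z$, that is, if and only if $z$ is the point $z_0\in\mathrm{Fl}(\Qm_p)$ fixed by $B$.

On the minimal compactification of the Siegel variety at infinite level, the preimage of the rational points under the Hodge--Tate period map is the closure of the ordinary locus \cite[\S3.3]{Sc}. The locus $|\mathrm{Ha}|\leq|p|$ therefore has a quasi-compact image which avoids $z_0$. So the norm of $Y$ on $\mathfrak n_z$ is bounded below, uniformly in $\tilde x$. By (c), there is an $s$ such that $\|Y\circ\theta\|\geq|p|^{s-1}$ for all $\UC$, $x$ and $\tilde x$.

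Take $h\geq2s+1$ so large that $J=\{g\in G(\Qm_p):g\equiv1\bmod p^{h-1}\}$ lies in $K_p$. Put $k=h+s-1$ and $\chi(g)=\zeta_k^{Y(g-1)}$. As $k\leq2h-2$, this is a character of $J$, and it is trivial on $J\cap B(\Qm_p)$.

On $\Bm_h$, the local system $a_x^*\LC$ is a sum of characters $\chi_Y$, corresponding to various lifts $\tilde x$. By proposition \ref{prop-mono} it has no cohomology. Let $\mathrm{pr}:\Bm_h\times\UC^\circ\to\UC^\circ$ be the projection. The sheaves $R^i\mathrm{pr}_*a^*\LC$ are overconvergent, and their stalks at rank one points are the cohomology of the fibres \cite[2.6.1, 8.2.3]{Hu}. So they vanish, and $R\Gamma(\Bm_h\times\UC^\circ,a^*\LC)=0$. Restriction to $y=0$ shows that $R\Gamma(\UC^\circ,\LC)$ is a direct factor of this complex.
\end{proof}

\section{Automorphic congruences}
\label{para-congruence}

Fix $m\geq1$, and put $\Lambda=\OC/\varpi^m$ and $r=2d+1$. Choose a strictly dominant character $\lambda$ with $\langle\lambda,\nu\rangle\neq0$ for all $\nu\in\Sigma$, and set
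$$P(u)=\prod_{\nu\in\Sigma}\bigl(1-u^{\langle\lambda,\nu\rangle}\bigr)\cdot\sum_{w\in W}u^{\langle\lambda,w\nu_0\rangle}\in\Zm[u^{\pm1}].$$
The leading coefficient of $P$ is $\pm1$. So $P(1+x)$ is non-zero modulo $l$, and it divides a power of $x$ in $(\Zm/l^m)[[x]]$.

\begin{nota}
We fix $b\geq1$ such that $P(1+x)^{2d+1}$ divides $x^b$ in $(\Zm/l^m)[[x]]$. We put $a=rb+1$, and we fix $N\geq1$ such that $(1+x)^{l^N}\equiv1\bmod(l^m,x^{a+1})$. These integers do not depend on $K$ or $\VC$.
\end{nota}

\begin{thm}\label{thm-main}
Let $Q$ be a set of $2d+1$ primes $p\equiv1\bmod l^N$ at which $G$ is split and $K_p$ is hyperspecial. If $t\in\RC$ kills $H^{\reg}$, then
$$t\circ\iota:R\Gamma_c(\sh_K,\VC/\varpi^m)\longrightarrow R\Gamma(\sh_K,\VC/\varpi^m)$$
is zero in the derived category of $\Lambda$-modules.
\end{thm}

\begin{proof}
Let $A=\OC[\Gamma]$ and $z=\prod_{p\in Q}z_p$. Let $\KC_c$ and $\KC$ be complexes of finite free right $A$-modules, in degrees $[-d,d]$, which represent $R\Gamma_c(\sh_{K(Q)},\VC)[d]$ and $R\Gamma(\sh_{K(Q)},\VC)[d]$. For an $A$-bimodule $\BC$ put
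$$\EC(\BC)=\Hom^\bullet_A(\KC_c,\KC\otimes_A\BC).$$
This complex lives in degrees $[-2d,2d]$ and is exact in $\BC$. The morphism $t\circ\iota$ is a class $\phi\in H^0(\EC(A))$. We must show that its image in $H^0(\EC(\Lambda))$ under the augmentation is zero.

\smallskip
(a) \textit{For $p\in Q$ and $j<0$, the element $z_p^{2d}$ kills $H^j(\EC(\BC))$. Moreover $z^{2d+1}\phi=0$.}

Write $\sigma$ for the stupid truncations. By theorem \ref{thm-kill}, $z_p$ kills $H^i(\KC_c)$ for $i>0$. The complex $\sigma^{>0}\KC_c$ is built from free modules in degrees $1,\dots,d$, so $z_p^d$ kills all its morphisms to $\KC_c$. Hence, up to homotopy, the endomorphism $z_p^d$ of $\KC_c$ factors through $\KC_c\to\sigma^{\leq0}\KC_c$. Theorem \ref{thm-kill} also shows that $z_p$ kills $H^i(\Hom_A(\KC,A))$ for $i>0$. So, dually, the endomorphism $z_p^d$ of $\KC$ factors through $\sigma^{\geq0}\KC\to\KC$.

Therefore $z_p^{2d}$ times a class in $H^j(\EC(\BC))$ factors through a morphism
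$$\psi:\sigma^{\leq0}\KC_c\longrightarrow(\sigma^{\geq0}\KC\otimes_A\BC)[j].$$
For $j<0$ this morphism is zero for degree reasons.

For the class $\phi$, the morphism $\psi$ is a linear map $\KC_c^0\to\KC^0$, and there are no homotopies. Invert $l$ and $z$, which replaces $A$ by a direct factor of the semisimple ring $L[\Gamma]$. Then $\iota$ is zero on cohomology in non-zero degrees. In degree zero its image lies in $H^{\reg}$, by lemma \ref{lem-z}. So $\phi$ becomes zero, and hence so does $\psi$. As $z$ is central in $L[\Gamma]$ and $\KC^0$ has no $l$-torsion, we get $z\psi=0$. Thus $z^{2d+1}\phi=0$.

\smallskip
(b) \textit{Thickenings of the augmentation.} For $p\in Q$, define $\Theta_p:T(\Fm_p)\to(\Lambda[x_p]/x_p^{a+1})^\times$ by $\Theta_p(t)=(1+x_p)^i$ when $\lambda(t)=g_p^i$. This makes sense because $l^N$ divides $p-1$. Let $M_p$ be the permutation module $\Lambda[G(\Fm_p)/B(\Fm_p)]$, and let $\mathbf 1\in M_p$ be the sum of its basis vectors. The representation $\Ind\Theta_p$ gives a ring homomorphism
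$$\OC[G(\Fm_p)]\longrightarrow\End_\Lambda(M_p)[x_p]/x_p^{a+1}.$$
It reduces modulo $x_p$ to the permutation representation, and by lemma \ref{lem-z} it sends $z_p$ to $P(1+x_p)$.

Let $\BC_p\subset\End_\Lambda(M_p)[x_p]$ be the subring of the elements whose constant term preserves the line $\Lambda\mathbf 1$. It is free over $\Lambda[x_p]$ and contains $x_p\End_\Lambda(M_p)[x_p]$. So we obtain homomorphisms
$$\OC[G(\Fm_p)]\longrightarrow\BC_p/x_p^a\BC_p\longrightarrow\BC_p/x_p\BC_p\longrightarrow\Lambda,$$
the last one being the action on $\Lambda\mathbf 1$. Their composite is the augmentation.

For $e=(e_p)\in\{1,\dots,a\}^Q$, put $\BC_e=\bigotimes_{p}\BC_p/x_p^{e_p}\BC_p$, the tensor product being over $\Lambda$. This is an $A$-algebra. Let $\EC_e=\EC(\BC_e)$, and let $\phi_e\in H^0(\EC_e)$ be the image of $\phi$. By (a) and the choice of $b$:
\begin{itemize}
\item each $x_p^b$ kills $H^j(\EC_e)$ for $j<0$;
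\item $\prod_{p\in Q}x_p^b$ kills $\phi_e$.
\end{itemize}
It is enough to prove that $\phi_{(1,\dots,1)}=0$.

\smallskip
(c) \textit{Descent.} For $I\subset Q$, let $e-bI$ be obtained from $e$ by subtracting $b$ from the $e_p$ with $p\in I$. We prove the following statement.

\emph{Let $0\leq j\leq r$, let $I\subset Q$ have $r-j$ elements, and suppose that $e_p>b$ for $p\in I$. Let $y\in H^{-j}(\EC_e)$. If $j=0$, suppose also that $y$ is killed by some $x_p^b$. Then $y$ maps to zero in $H^{-j}(\EC_{e-bI})$.}

We use descending induction on $j$. For $j=r>2d$ the group is zero. For $j<r$, choose $p\in I$ with $x_p^by=0$, and let $e'$ be obtained from $e$ by replacing $e_p$ by $b$. We have an exact sequence of bimodules
$$0\longrightarrow\BC_{e-b\{p\}}\xrightarrow{\ x_p^b\ }\BC_e\longrightarrow\BC_{e'}\longrightarrow0 .$$
The image $y'$ of $y$ in $H^{-j}(\EC_{e-b\{p\}})$ is sent by the first arrow to $x_p^by=0$. So $y'=\partial y''$ for some $y''\in H^{-j-1}(\EC_{e'})$. By induction, $y''$ maps to zero when $b$ is subtracted from the exponents indexed by $I-\{p\}$. As $\partial$ commutes with these reductions, the same holds for $y'$. The statement follows.

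Now number the variables $x_1,\dots,x_r$, and let $\phi_i$ be the class $\phi_e$ for $e=(a-ib,\dots,a-ib)$. We claim that $(x_{i+1}\cdots x_r)^b\phi_i=0$ for $0\leq i\leq r$. The case $i=0$ is in (b). To pass from $i$ to $i+1$, apply the statement with $j=0$ to $y=(x_{i+2}\cdots x_r)^b\phi_i$. For $i=r$ we get $\phi_{(1,\dots,1)}=0$.
\end{proof}

\begin{coro}\label{coro-lift}
Let $Q$ be as in theorem \ref{thm-main}, and let $\mathcal H$ be an $\RC$-stable lattice in $H^{\reg}$.
\begin{enumerate}[(i)]
\item For every $i$, the $\RC$-module $H^i_!(\sh_K,\VC/\varpi^m)$ is a subquotient of a finite sum of copies of $\mathcal H$.
\item Suppose that $\VC$ is a lattice in $\xi$. Then every system of eigenvalues of $\Tm^{S\cup Q}$ occurring in $H^*_!(\sh_K,\VC/\varpi^m)$ is the reduction of that of a discrete automorphic representation $\pi$. This $\pi$ is $\xi$-cohomological in degree $d$, has $K(Q)$-fixed vectors, and is regular at every $p\in Q$.
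\end{enumerate}
\end{coro}

\begin{proof}
The image $\RC'$ of $\RC$ in $\End_\OC(\mathcal H)$ embeds, as an $\RC$-module, in a finite sum of copies of $\mathcal H$. By the theorem, $H^i_!(\sh_K,\VC/\varpi^m)$ is a finite $\RC'$-module. This gives (i). Then (ii) is the lemma of Deligne and Serre applied to $\mathcal H$.
\end{proof}

\rem For $m$ large, the torsion submodule of $H^i_!(\sh_K,\VC)$ embeds in $H^i_!(\sh_K,\VC/\varpi^m)$, so the corollary applies to it. If $\sh_K$ is compact, the $\OC$-valued eigenvalues of any $\xi$-cohomological representation of level $K$, tempered or not, factor modulo $\varpi^m$ through the Hecke algebra of $H^{\reg}$.

\section{Galois representations for unitary groups}
\label{para-galois}

Let $F$ be a CM field with maximal totally real subfield $F^+$. We consider unitary similitude groups $G$ in $n$ variables of two types.
\begin{itemize}
\item[(K)] $G$ is attached to a division algebra over $F$, with any signature, as in \cite{Kot}. The KHT groups of \cite{HT,Bo3} are of this type.
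\item[(U)] $F=F^+E_0$ with $E_0$ imaginary quadratic, and $G=GU(\mathsf V)$ for a hermitian space $\mathsf V$ over $F$.
\end{itemize}
Suppose that $G$ is a KHT group or is of type (U). We call \emph{split} the places $v$ of $F$ above primes which are split in $E_0$. For a split $v$ outside $S$, let $T_{v,i}$ be the standard Hecke operators of $GL_n(F_v)$, and put
$$P_v(X)=\sum_{i=0}^n(-1)^iq_v^{i(i-1)/2}T_{v,i}X^{n-i}.$$

Let $\pi$ be discrete automorphic and $\xi$-cohomological. By base change (\cite[VI.1.1, VI.2.1]{HT} and \cite{Sh}) and \cite[Th.~3.2.3]{CH}, there is a semisimple representation $\rho_\pi:\gal(\overline F/F)\to GL_n(\Qlb)$. It is de Rham, with distinct Hodge--Tate weights determined by $\xi$. At the split places $v\nmid l$ where $G$ is a general linear group, it matches $\pi_v$ up to semisimplification. In particular its Frobenius polynomials are the $P_v$.

If $\pi$ is regular at one prime and $\Sigma$ contains the coroots, then the inertial characters there are distinct. So no Speh representation occurs in the base change, and $\pi$ is tempered in the sense of Arthur.

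\begin{coro}\label{coro-det}
Let $\VC$ be a lattice in $\xi$. Let $\Tm_m$ be the quotient of the algebra generated by the $T_{v,i}$ by the ideal of those $t$ for which $t\circ\iota=0$ modulo $\varpi^m$; in the compact case this is the Hecke algebra of $R\Gamma(\sh_K,\VC/\varpi^m)$. There is a continuous $n$-dimensional determinant of $\gal(\overline F/F)$ with values in $\Tm_m$, which is unramified with Frobenius polynomial $P_v$ at every split $v$ outside $S$. It is the image of a determinant over a reduced finite flat $\OC$-algebra whose $\Qlb$-points are representations $\rho_\pi$, with $\pi$ of weight $\xi$ and of level $K(Q)$.
\end{coro}

\begin{proof}
The algebra generated on $H^{\reg}$ by the $T_{v,i}$, for $v$ outside $S\cup Q$, is reduced and finite flat. By Chebotarev's theorem, the $\rho_\pi$ glue to a determinant over it \cite[Ex.~2.32]{Ch}. By theorem \ref{thm-main} this algebra maps to $\Tm_m$. Two disjoint sets $Q$ give the same determinant, again by Chebotarev's theorem, and this takes care of the places above $Q$.
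\end{proof}

For groups of type (U) we will identify the Galois action on $H^{\reg}$ by means of the congruence relation. The next lemma is in the spirit of \cite{Ne}; it uses the freedom we have in choosing $\Sigma$.

\begin{lemma}\label{lem-image}
For every $n$ there is an integer $c(n)$ with the following property. Let $R$ and $\sigma$ be continuous $\Qlb$-representations of a profinite group, with $R$ semisimple of dimension $n$ and $\sigma$ irreducible. Suppose that:
\begin{enumerate}[(1)]
\item the restriction of $R$ to every open subgroup is multiplicity free;
\item for every $g$, each eigenvalue of $\sigma(g)$ is an eigenvalue of $R(g)$;
\item the eigenvalues $\gamma_1,\dots,\gamma_n$ of some $R(\gamma)$ satisfy $\prod\gamma_i^{a_i}\neq1$ for all non-zero $(a_i)\in\Zm^n$ with $\sum a_i=0$ and $|a_i|\leq c(n)$.
\end{enumerate}
Then $\sigma$ is a constituent of $R$.
\end{lemma}

\begin{proof}
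Let $H$ be the Zariski closure of the image of $R\oplus\sigma$; it is reductive. Condition (2) is closed, so it holds on $H$. The kernel of $R$ on $H$ is then unipotent, hence trivial, and we view $H$ inside $GL_n$. By (1), $R|_{H^0}=\bigoplus V_i$ with the $V_i$ irreducible and pairwise non-isomorphic. Let $M=\prod GL(V_i)$, with centre $Z$.

The group $H'=H^0Z$ is generated by $Z$ and a semisimple subgroup of $M$, so it lies in one of finitely many conjugacy classes. Its centralizer is $Z$, so it has finite index in its normalizer. Hence $R(\gamma)^e\in H'$ for some $e\geq1$ depending only on $n$. If $H'$ had rank less than $n$, the eigenvalues of its elements would satisfy one of finitely many multiplicative relations of total degree zero. For $c(n)$ large this contradicts (3). So $H'$ has rank $n$. It is then a Levi subgroup, so $H'=M$ and $H^0\supset M^{\mathrm{der}}$.

It follows that the weights of a maximal torus $T^0$ of $H^0$ on $R$ are pairwise distinct. By (2), every weight of $\sigma$ is one of them. Looking at a highest weight, we see that $\sigma|_{H^0}$ contains one of the $V_i$, say $V_1$. Let $H_1$ be its stabilizer. By Clifford theory, $\sigma=\Ind_{H_1}^H(V_1\otimes\tau)$ for an irreducible representation $\tau$ of $H_1/H^0$. It remains to show that $\tau$ is trivial.

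For $h\in H_1M$ and a scalar $\zeta$, put $\Phi_\zeta(h)=\prod(\zeta\alpha-\alpha')$, where $\alpha$ and $\alpha'$ run over the eigenvalues of $h$ on $V_1$ and on $R$ respectively. If $h\in H_1$ and $\zeta$ is an eigenvalue of $\tau(h)$, then $\Phi_\zeta(h)=0$ by (2).

Suppose first that $h\in H\cap M$. Multiplying by $M^{\mathrm{der}}$, we may assume that $h\in Z$. Then $\Phi_\zeta$ vanishes on $hT^0$, so one of its factors does. As the weights are distinct, $\zeta=1$. So $\tau$ is trivial on $H\cap M$.

Now let $h\in H_1$ be arbitrary, and write $R(\gamma)^e\in M^{\mathrm{der}}z_1$ with $z_1\in Z$. For $u\in M^{\mathrm{der}}$, the function $z\mapsto\Phi_\zeta(huz)$ on $Z$ is a homogeneous polynomial of degree at most $n^2$. It vanishes at all the powers of $z_1$. Its monomials take distinct values at $z_1$, by (3) with $c(n)$ large, because the $n!$-th powers of the coordinates of $z_1$ are monomials of the same bounded degree in the $\gamma_i$. So this function is zero, and $\Phi_\zeta$ vanishes on $hM$. But an element of $hM$ can have arbitrary eigenvalues on $V_1$, independently of the others. Hence $\zeta=1$.
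\end{proof}

\section{Answers to the questions of \cite{EG}}

We say that $G$ is of type (U1) if it is of type (U), if $F^+\neq\Qm$, and if $\mathsf V$ has signature $(n-1,1)$ at one real place and is positive definite at the others. The Shimura datum is normalized as in \cite{HT}, so that $E=F$. For a place $\mathfrak p$ of $E$, let $H_{\mathfrak p}$ be the Hecke polynomial of Blasius and Rogawski. Its value at $\pi$ is the characteristic polynomial of Frobenius predicted by Langlands.

For KHT groups and in type (U1), the $H_{\mathfrak p}(\pi)$ at the places of degree one are the Frobenius polynomials of a representation $R_\pi$. It is a twist by a character of $\rho_\pi$ or of its dual, according to the conventions \cite[VII.1]{HT}.

\begin{thm}\label{thm-const}
Let $G$ be of type (K) or (U1), and let $\mf:\Tm^S\to\Flb$ be a system of eigenvalues occurring in $H^*(\sh_K,\VC\otimes\Flb)$. Let $\overline R$ be a continuous $\Flb$-representation of $\gal(\overline E/E)$ whose Frobenius polynomials are the $H_{\mathfrak p}\bmod\mf$ at a set of places of density one. Then every irreducible Galois subquotient of $H^*(\sh_K,\VC\otimes\Flb)_\mf$ is a subquotient of $\overline R$.

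For KHT groups and in type (U1), such an $\overline R$ exists. It is a twist of $\bar\rho_\mf$ or of its dual, where $\bar\rho_\mf$ is the semisimple representation with Frobenius polynomials $P_v\bmod\mf$.
\end{thm}

\begin{proof}
The variety is compact. By the Hochschild--Serre spectral sequence, we may shrink $K_l$ and take $\VC$ trivial. Choose $\Sigma$ so that it contains, in each factor $GL_n$, the cocharacters $(a_i)$ appearing in lemma \ref{lem-image}(3). Apply corollary \ref{coro-lift} with $m=1$. A constituent of $H^*(\sh_K,\Flb)_\mf$ then occurs in the reduction of an irreducible Galois subquotient $\sigma$ of the $\pi^\infty$-part of $H^d$, for some $\pi$ which lifts $\mf$ and is regular at $Q$. For KHT groups and in type (U1), the reductions of $\rho_\pi$ and $R_\pi$ give $\bar\rho_\mf$ and $\overline R$.

In type (K), theorem \ref{thm-kill} shows that $\pi^\infty$ occurs only in degree $d$. By Kottwitz's theorem \cite[Th.~1]{Kot}, for almost all $\mathfrak p$ the Frobenius polynomial on its multiplicity space is a fixed power of $H_{\mathfrak p}(\pi)$. We conclude by the theorems of Chebotarev and Brauer--Nesbitt.

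In type (U1), we apply lemma \ref{lem-image} to $R_\pi$ and $\sigma$. Condition (1) holds because the Hodge--Tate weights are distinct. Condition (2) follows from the congruence relation $H_{\mathfrak p}(\mathrm{Frob}_{\mathfrak p})=0$, proved for all Hodge type varieties in \cite{Wu}, and from Chebotarev's theorem. For (3), take a place $v$ above $p\in Q$, and let $\gamma$ be an element of the inertia group at $v$ corresponding to $g_p$. Up to a common factor and up to inversion, the eigenvalues of $R_\pi(\gamma)$ are the values at $g_p$ of the characters inducing $\pi_v$. So (3) is the regularity of $\pi_p$. Hence $\sigma\subset R_\pi$.
\end{proof}

Keep $\mathsf V$ as in type (U1). Let $X_K$ be the Shimura variety of the unitary group $U(\mathsf V)$ at a neat level $K$. It is smooth and projective over $F$, of dimension $n-1$, and is uniformized by the ball $\mathbb D$ of negative lines. Now $\mf$ denotes a system of eigenvalues of the $T_{v,i}$.

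\begin{lemma}\label{lem-U}
If $H^*(X_K,\Flb)_\mf\neq0$, then $\bar\rho_\mf$ exists, and every irreducible Galois subquotient of $H^*(X_K,\Flb)_\mf$ has the same dimension as some constituent of $\bar\rho_\mf$. In particular this dimension is at most $n$.
\end{lemma}

\begin{proof}
For $n=1$ the Galois action is abelian, so let $n\geq2$. We may shrink $K$ and enlarge $S$. The map $(g,z)\mapsto(zg,z)$ is an embedding of Shimura data $U(\mathsf V)\times E_0^\times\to GU(\mathsf V)\times E_0^\times$, and both sides have the same dimension. By \cite[1.15]{De}, at suitable levels it identifies $X_K\times Z$ with an open and closed subvariety of $\sh_{K'}\times Z'$. Here $Z$ and $Z'$ are finite, with abelian Galois action. The identification is compatible with almost all the $T_{v,i}$. So the constituents of $H^*(X_K,\Flb)_\mf$ are twists of constituents of $H^*(\sh_{K'},\Flb)_\mf$, and theorem \ref{thm-const} applies.
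\end{proof}

Let $n\geq2$. Fix $x_0\in\mathsf V$ with totally positive norm. For a $K$-stable compact open set $\Omega\subset\mathsf V\otimes\Am^\infty$ containing $x_0$, and for $j\geq1$, put
$$Y_j=U(\mathsf V)(F^+)\big\backslash\bigl\{(x_1,\dots,x_j,z,g)\bigr\}\big/K.$$
Here $z\in\mathbb D$, $g\in U(\mathsf V)(\Am^\infty)$, and the $x_i\in\mathsf V$ satisfy $(x_i,x_i)=(x_0,x_0)$, $x_i\perp z$ and $g^{-1}x_i\in\Omega$.

These are Kudla's special cycles \cite{Ku}. Each $Y_j$ is a finite disjoint union of Shimura varieties for the spaces $\langle x_1,\dots,x_j\rangle^\perp$, which are of the same kind as $\mathsf V$ and of smaller dimension. The maps $Y_j\to Y_1\to X_K$ are morphisms of Shimura varieties, so they are defined over $F$. As $K$ is neat, $Y_j$ maps bijectively onto the $j$-fold fibre product of $Y_1$ over $X_K$, so the two have the same \'etale cohomology. Let $D_\Omega$ be the image of $Y_1$; it is a divisor in $X_K$.

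\begin{lemma}\label{lem-ample}
For $\Omega$ large enough, $X_K-D_\Omega$ is affine.
\end{lemma}

\begin{proof}
We use an averaging argument, as in \cite{Ve}. Complete $\varinjlim_{K'}H^{1,1}(X_{K'},\mathbb R)$ for the normalized $L^2$-norm of harmonic forms. The group $U(\mathsf V)(\Am^\infty)$ acts by isometries. Let $\eta$ be the element of smallest norm in the closed convex hull of the orbit of the class of one divisor $D_\Omega$. It is unique, hence invariant. So it has level $K$, and it comes from a form on $\mathbb D$ invariant under $U(\mathsf V)(F^+)$. By real approximation, it is a multiple of the invariant K\"ahler form. The multiple is positive, because the normalized degree is constant and positive on the orbit.

Averaging over $K$, we see that $\eta$ is a limit, in $H^{1,1}(X_K,\mathbb R)$, of classes of effective $\Qm$-divisors, each supported on some $D_\Omega$. The K\"ahler cone is open, so one of these divisors is ample. Removing further divisors from a smooth affine variety leaves it affine.
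\end{proof}

\begin{thm}\label{thm-ball}
Let $l$ be any prime.
\begin{enumerate}[(i)]
\item The irreducible Galois subquotients of $H^i(X_K,\Flb)$ have dimension at most $i+1$.
\item If $\bar\rho_\mf$ is irreducible then, for every $\VC$, the module $H^i(X_K,\VC)_\mf$ is zero for $i\neq n-1$, and is free for $i=n-1$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) We use induction on $n$. For $i\geq n-1$ the statement follows from lemma \ref{lem-U}. Let $i<n-1$ and choose $\Omega$ as in lemma \ref{lem-ample}. By Artin's theorem, $H^i(X_K,\Flb)$ injects into $H^i(D_\Omega,\Flb)$. Cohomological descent along the finite surjection $Y_1\to D_\Omega$ gives a Galois equivariant spectral sequence
$$E_1^{a,b}=H^b(Y_{a+1},\Flb)\Longrightarrow H^{a+b}(D_\Omega,\Flb).$$
By induction, the constituents of the terms with $a+b=i$ have dimension at most $b+1\leq i+1$.

(ii) By lemma \ref{lem-U}, all the constituents of $H^*(X_K,\Flb)_\mf$ have dimension $n$. By (i), this cohomology therefore vanishes in degrees $i<n-1$, at every level. By the Hochschild--Serre spectral sequence, the same holds with coefficients in $\VC/\varpi$. Poincar\'e duality replaces $\bar\rho_\mf$ by a twist of its dual, so it gives the vanishing for $i>n-1$. Thus $H^*(X_K,\VC/\varpi)_\mf$ is concentrated in degree $n-1$, which implies (ii).
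\end{proof}

\end{document}
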